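# Cohomology of moduli spaces of stable principal bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** The moduli space of stable bundles on a curve is non-compact when the rank and degree are not coprime, and the Harder–Narasimhan recursion no longer gives its Betti numbers. We identify its rational cohomology, weight by weight, with the cohomology of an explicit finite complex. This holds for every semisimple structure group, every topological type, and every genus $g\ge 2$.

We then compute the tautological ring of this space in its top $2g$ degrees. For stable bundles of rank $r$ and degree $0$ on a curve of large genus, the last non-zero degree of this ring falls short of the real dimension by exactly $3r(r-1)2^{r-2}$.

## 1 Introduction

**1.1.1. Overview.** Let $C$ be a smooth projective complex curve of genus $g\ge2$. The Betti numbers of the moduli space of stable bundles on $C$ of coprime rank and degree were found by Harder and Narasimhan [HN], Desale and Ramanan [DR], and Atiyah and Bott [AB].

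Without coprimality, there are three objects to consider. The cohomology of the semistable stack is known for every reductive group [AB, LR, LS]. The intersection cohomology of the projective moduli space was studied by Kirwan [Kir], and is described by Mozgovoy and Reineke [MR] and by Bu, Davison, Ibáñez Núñez, Kinjo and Pădurariu [BDIKP].

The third object is the moduli space $M^{\mathrm s}$ of stable bundles itself. Stratification gives its virtual Hodge polynomial, as in [MOV], but this does not determine its Betti numbers, because its cohomology is not pure. In rank two, the topology of the pair formed by the moduli space and its reducible locus was analysed by Cappell, Lee and Miller [CLM]. We know of no determination of $H^*(M^{\mathrm s})$ for general rank and degree. This paper gives one, for all semisimple groups.

**1.1.2. The resolution theorem.** Let $G$ be semisimple with Weyl group $W$, and fix a topological type. Each flat $F$ of the root arrangement determines a Levi subgroup $L_F$. We call $F$ *admissible* if bundles of the given type can be induced from $L_F$-bundles of degree zero. We write $\mathcal B_F^{\mathrm{ss}}$ for the stack of such semistable $L_F$-bundles.

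For example, for $\mathrm{PGL}_r$-bundles of degree $d$, the admissible flats are the partitions of $\{1,\dots,r\}$ whose block sizes are divisible by $r/\gcd(r,d)$.

Our first result, Theorem 4.1.3, states that
$$\mathrm{Gr}^{\mathsf W}_w H_c^{w+p}(M^{\mathrm s})\simeq H^p(K^{\bullet,w}),\qquad K^{p,w}=\Bigl(\bigoplus_{0=F_0\subsetneq\dots\subsetneq F_p}H^w(\mathcal B^{\mathrm{ss}}_{F_p})\Bigr)^{W},$$
where the sum is over chains of admissible flats. The terms are spaces of polynomials modulo relations given by known intersection numbers, and the differential restricts polynomials to linear subspaces. Every Betti number of $M^{\mathrm s}$ is thus given by ranks of explicit rational matrices.

The complex is related to the sequences of Chang–Skjelbred [CS] and Atiyah–Bredon [Bre] for torus actions, and to the centralizer decomposition of Jackowski and McClure [JM]. Lawson [Law] similarly relates all unitary representations of a group to the irreducible ones.

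**1.1.3. The resonance theorem.** Our second result, Theorem 4.2.3, computes $H^0(K^{\bullet,w})$ for $w<2g$. In this range, it is freely generated over $H^*(\mathrm{Bun}_G)$ by one class $\Xi$ of degree $2c$, where
$$c=\tfrac32\sum_{F}(\dim G-\dim L_F),$$
summed over all admissible lines $F$. These lines are not counted up to conjugacy, so $c$ can grow exponentially with the rank.

For $\mathrm{SL}_2$, the class $\Xi$ is a multiple of Zagier's class $\alpha\beta+2\gamma$ [Zag]. For $\mathrm{SL}_r$, it is built from the *resonance arrangement*, which consists of the hyperplanes $\sum_{i\in I}d_i=0$ in the space of degrees of split bundles.

**1.1.4. Applications.** For $g>c$, we find the top degree of the tautological ring of $M^{\mathrm s}$. We also bound the dimension of complete subvarieties of $M^{\mathrm s}$, show that $H^*(M^{\mathrm s})$ is unchanged by isogenies, and give the top $2g$ Betti numbers in closed form when $\gcd(r,d)=2$.

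**1.1.5. What remains open.** We do not obtain a closed formula or a numerical recursion for all the Betti numbers, even in rank three. In general our answer is the finite complex above.

**1.1.6. Conventions.**

- Cohomology has rational coefficients, and $\mathsf W$ is the weight filtration. Mixed Hodge structures on equivariant cohomology are defined by algebraic approximations of the Borel construction.
- $G$ is a connected semisimple complex group, with maximal torus $T$ and cocharacter lattice $\Lambda$. We fix a $W$-invariant inner product on $\mathfrak t=\Lambda\otimes\mathbb Q$.
- We fix $\theta\in\pi_1(G)$, and write $\Lambda_\theta\subset\Lambda$ for the corresponding coset of the coroot lattice.

## 2 Framed bundles

### 2.1 Admissible flats

**2.1.1. Semistable bundles.** Let $\mathcal B$ be the stack of $G$-bundles of type $\theta$. We use the following results of Ramanathan [Ram] and Ramanan–Ramanathan [RR].

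1. The semistable locus $\mathcal B^{\mathrm{ss}}$ is smooth and of finite type, and has a projective good moduli space $M$. Its closed points are the polystable bundles. A polystable bundle is stable exactly when its automorphism group is finite. The stable locus $M^{\mathrm s}\subset M$ is an open orbifold of dimension $D=(g-1)\dim G$.
2. Let $L$ be connected and reductive, and let $E$ be an $L$-bundle whose associated line bundles all have degree zero. Then $E$ is semistable if and only if its adjoint bundle is. In that case, every associated vector bundle $E(V)$ is semistable of degree zero.

**2.1.2. Flats.** A *flat* is an intersection $F\subset\mathfrak t$ of root hyperplanes, including $\mathfrak t$ itself. Let $S_F\subset T$ be the corresponding subtorus, $L_F$ its centralizer in $G$, and $W_F$ the Weyl group of $L_F$. Then $S_F$ is the connected centre of $L_F$, the group $W_F$ is the pointwise stabilizer of $F$, and the coroots of $L_F$ span $F^\perp$.

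We call $F$ *admissible* if $\Lambda_\theta\cap F^\perp\ne\varnothing$. This set is then a single coset of the coroot lattice of $L_F$, so it determines a connected component $\mathcal B_F$ of the stack of $L_F$-bundles. We have $\mathcal B_0=\mathcal B$.

If $F\subset F'$ and $F'$ is admissible, then so is $F$, and extension of structure group gives a map $\mathcal B_{F'}\to\mathcal B_F$. By 2.1.1(2), a bundle is semistable if and only if its image is.

An element $w\in W$ induces isomorphisms $H^*(\mathcal B^{\mathrm{ss}}_F)\simeq H^*(\mathcal B^{\mathrm{ss}}_{wF})$. These are the identity when $w\in W_F$.

### 2.2 Fixed loci

**2.2.1.** In this section, we realize all the stacks $\mathcal B_F^{\mathrm{ss}}$ using a single variety. Fix $x_0\in C$, and let $X$ be the stack of bundles in $\mathcal B^{\mathrm{ss}}$ with a trivialization at $x_0$. Thus $\mathcal B^{\mathrm{ss}}=X/G$.

**2.2.2. Lemma.** *The stack $X$ is a smooth quasi-projective variety, and $X\to M$ is a good quotient by $G$.*

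*Proof.* Let $a$ be an automorphism of a semistable bundle $E$ that is trivial at $x_0$, and let $V$ be a faithful representation. Then $a-1$ is a section of $E(\mathrm{End}\,V)(-x_0)$. This bundle is semistable of negative degree, so $a=1$. Hence $X$ is a smooth algebraic space of finite type.

The map $X\to\mathcal B^{\mathrm{ss}}$ is affine, and $\mathcal B^{\mathrm{ss}}\to M$ is cohomologically affine. So $X\to M$ is affine by Serre's criterion [Alp, §3], and $\mathcal O_M$ is its sheaf of invariant functions. ∎

Write $X_F\subset X$ for the fixed locus of $S_F$.

**2.2.3. Lemma.**

1. *For each $x\in X$, there is a flat $F_x$ such that the identity component of the stabilizer $T_x$ is $S_{F_x}$. Thus $x\in X_F$ if and only if $F\subset F_x$.*
2. *If $F$ is admissible, then $X_F/L_F\simeq\mathcal B_F^{\mathrm{ss}}$. Otherwise $X_F$ is empty.*

The first part is an instance of the special face closure of Bu, Halpern-Leistner, Ibáñez Núñez and Kinjo [BHIK, §4]. We give a direct proof.

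*Proof.* Suppose that a subtorus $S\subset T$ fixes the framed bundle $E$. Then $S$ acts on $E$ by automorphisms. By rigidity of homomorphisms from a torus, the locus
$$\{e\in E: s\cdot e=e\cdot s\text{ for all }s\in S\}$$
is a reduction of $E$ to the centralizer of $S$, containing the framing. This centralizer is $L_F$, where $F$ is the smallest flat containing the cocharacters of $S$. The centre of $L_F$ acts on the reduction, so $S_F$ also fixes the framed bundle. This proves (1).

The $S_F$-weight subbundles of $E(\mathfrak g)$ are direct summands of a semistable bundle of degree zero, so they have degree zero. The type of the reduction is therefore represented in $\Lambda_\theta\cap F^\perp$. The reduction is semistable by 2.1.1(2). The construction works in families and is inverse to extension of structure group, which proves (2). ∎

## 3 Tautological rings

### 3.1 A polynomial model

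**3.1.1. The Atiyah–Bott theorems.** Let $P_1,\dots,P_\ell$ be free homogeneous generators of $\mathbb Q[\mathfrak t]^{W_F}$. Each gives a characteristic class of the universal bundle on $\mathcal B_F\times C$. We use the following results of [AB]; see also [HS].

1. $H^*(\mathcal B_F)$ is the free graded commutative algebra on the Künneth components of positive degree of these classes.
2. Restriction to $H^*(\mathcal B_F^{\mathrm{ss}})$ is surjective. In particular, $H^w(\mathcal B_F^{\mathrm{ss}})$ is pure of weight $w$.
3. The Harder–Narasimhan stratum of type $\mu$ has codimension $\sum(\alpha(\mu)+g-1)$, summed over the roots of $L_F$ with $\alpha(\mu)>0$.

**3.1.2. The rings $A_F$.** Choose a basis $1,e_1,\dots,e_{2g},\omega$ of $H^*(C)$, with the $e_j$ symplectic and $e_je_{j+g}=\omega$.

Let $R$ be the free graded commutative algebra on the coordinates of $\mathfrak t$-valued variables $t$, $\psi^1,\dots,\psi^{2g}$ and $d$, of degrees $2$, $1$ and $0$ respectively. Put
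$$\mathbf x=t+\sum_j\psi^je_j+d\,\omega .$$
For a polynomial $P$ on $\mathfrak t$, define elements $b^j(P),f(P)\in R$ by
$$P(\mathbf x)=P(t)+\sum_j b^j(P)\,e_j+f(P)\,\omega .$$

Let $R_F$ be the quotient of $R$ by the equations $d\in F^\perp$. Let $A_F\subset R_F$ be the subalgebra generated by $P(t)$, $b^j(P)$ and $f(P)$, for $P\in\mathbb Q[\mathfrak t]^{W_F}$. We write $A=A_0$.

**3.1.3. Change of variables.** Suppose that $P=(P_1,\dots,P_\ell)$ is a tuple of polynomials in another tuple $Q=(Q_1,\dots,Q_\ell)$, with Jacobian matrix $J$. Taylor expansion gives
$$b^j(P)=J\,b^j(Q),\qquad f(P)=J\,f(Q)+(\text{terms quadratic in the }b^j(Q)),$$
with coefficients in $\mathbb Q[t]$. Over any ring in which $\det J$ is invertible, this is an invertible change of generators.

**3.1.4. Lemma.** *For admissible $F$, there is an isomorphism $H^*(\mathcal B_F)\simeq A_F$. Under these isomorphisms, pullback along $\mathcal B_{F'}\to\mathcal B_F$ is induced by $R_F\to R_{F'}$.*

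*Proof.* Restrict to the stack of $T$-bundles of degree $\lambda\in\Lambda_\theta\cap F^\perp$. The characteristic class given by $P$ becomes $P(\mathbf x)$ evaluated at $d=\lambda$. These degrees are Zariski dense in $F^\perp$, so we obtain a surjection $H^*(\mathcal B_F)\to A_F$ compatible with pullbacks.

By 3.1.3, the elements $b^j(P_i)$ and $f(P_i)$ freely generate $R\otimes_{\mathbb Q[t]}\mathbb Q(t)$. Passing to $R_F$ sets $f(P_i)=0$ for the linear $P_i$, and imposes no other relation. The generators in 3.1.1(1) therefore remain free in $R_F$. ∎

### 3.2 Relations

**3.2.1. The stable range.** By 3.1.1(3), the unstable locus in $\mathcal B_F$ has codimension at least $g$. Hence
$$H^w(\mathcal B_F^{\mathrm{ss}})=A_F^w\qquad\text{for }w<2g .$$
In the rest of this section, we describe the relations in all degrees.

**3.2.2. Lemma.** *Let $L'\to L$ be an isogeny of connected reductive groups, and let $\mathcal C'\to\mathcal C$ be an induced map between components of their stacks of bundles. Then $H^*(\mathcal C^{\mathrm{ss}})\to H^*(\mathcal C'^{\,\mathrm{ss}})$ is an isomorphism.*

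*Proof.* The two groups have the same rational characteristic classes, so the map is surjective. The stack $\mathcal C'^{\,\mathrm{ss}}$ is the preimage of $\mathcal C^{\mathrm{ss}}$, and is a gerbe with finite band over a finite étale cover of it. So the map is injective. ∎

Each $L_F$ has an isogeny to a product of a torus and simple groups. It therefore suffices to describe the relations for semisimple, or even simple, groups.

**3.2.3. Adding flags.** Let $\mathrm{Fl}$ be the flag variety of $G$. Choose rational weights $\lambda_1,\dots,\lambda_k$ in a fixed small neighbourhood of a strictly dominant weight. We require that
$$\sum_i\langle w_i\lambda_i,\nu\rangle\ne0$$
for all $w_i\in W$ and every $\nu$ spanning a one-dimensional flat.

These weights linearize the action on $Y=X\times\mathrm{Fl}^k$. Let $N_k=Y^{\mathrm{ss}}/\!/G$ be the quotient relative to $M$. It is a projective variety, the moduli space of parabolic bundles with $k$ marked points and small weights proportional to the $\lambda_i$, with the marked points taken at $x_0$.

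**3.2.4. Proposition.** *The variety $N_k$ is an orbifold. Its cohomology is generated by $A$ and the first Chern classes of the line bundles associated with the flags. For $k$ large in terms of $w$, a class $a\in A^w$ vanishes on $\mathcal B^{\mathrm{ss}}$ if and only if $\int_{N_k}ah=0$ for every polynomial $h$ in these generators.*

*Proof.* Suppose that a point of $Y^{\mathrm{ss}}$ is fixed by a non-trivial subtorus of $T$. By Lemma 2.2.3, and the same fact for $\mathrm{Fl}$, it is fixed by $S_F$ for some line $F$. The weight of $S_F$ on the linearization must then vanish, contradicting our choice of weights. So closed orbits in $Y^{\mathrm{ss}}$ have finite stabilizers, and hence all orbits do.

Thus $H^*(N_k)=H_G^*(Y^{\mathrm{ss}})$ is pure. Restriction from a smooth variety to an open subset is surjective on $\mathsf W_iH^i$ [Del], which gives the generators.

The set $Y^{\mathrm{ss}}$ contains $X\times(\mathrm{Fl}^k)^{\mathrm{ss}}$. An unstable tuple of flags has positive total Hilbert–Mumford weight for some maximal parabolic subgroup. A flag in general position to this subgroup contributes at most $-u$, and any flag contributes at most $v$, for constants $u,v>0$ independent of $k$. So at least $ku/(u+v)$ of the flags are in special position, and the unstable locus has codimension at least $ku/(u+v)-\dim G$.

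For large $k$, the map $H^w_G(X)\to H^w(N_k)$ is therefore injective. We conclude by Poincaré duality. ∎

**3.2.5. Remark.** Moving the marked points apart does not change these integrals. They are given by Witten's formula for intersection pairings, together with its derivatives in the parabolic weights. Meinrenken [Mei] proved this formula for all compact simple groups and all markings for which the moduli space is an orbifold. We use this only to make the complex $K$ explicit. It plays no part in the proofs below.

## 4 Main results

### 4.1 The resolution theorem

**4.1.1.** In this section, we compute $H_c^*(M^{\mathrm s})$. The main step is to replace the strictly semistable locus by the union of the smooth varieties $X_F$.

**4.1.2. The complex.** Set
$$K^{p,w}=\Bigl(\bigoplus_{0=F_0\subsetneq\dots\subsetneq F_p}H^w(\mathcal B^{\mathrm{ss}}_{F_p})\Bigr)^{W},$$
summed over chains of admissible flats, with differential
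$$(\partial a)(F_0,\dots,F_{p+1})=\sum_{i=1}^{p+1}(-1)^i\,a(F_0,\dots,\widehat{F_i},\dots,F_{p+1})\big|_{\mathcal B^{\mathrm{ss}}_{F_{p+1}}}.$$

**4.1.3. Theorem.** *For all $p$ and $w$, there is an isomorphism of Hodge structures*
$$\mathrm{Gr}^{\mathsf W}_wH_c^{w+p}(M^{\mathrm s})\simeq H^p(K^{\bullet,w}).$$
*In particular, $\dim H^{2D-i}(M^{\mathrm s})=\sum_p\dim H^p(K^{\bullet,i-p})$.*

The proof is given in 4.1.7.

**4.1.4. A spectral sequence.** For a flat $F$, let $C^\bullet(F)$ be the complex of $\mathbb Q$-valued functions on chains of flats $0=F_0\subsetneq\dots\subsetneq F_p\subset F$, with the differential above. It equals $\mathbb Q$ in degree zero if $F=0$. Otherwise it is acyclic, because the poset of non-zero flats in $F$ has a largest element.

Put $Z=\bigcup_{F\ne0}X_F$. By Lemma 2.2.3(1), the complex of sheaves with terms $\bigoplus_{F_\bullet}\mathbb Q_{X_{F_p}}$ has stalk $C^\bullet(F_x)$ at $x$. It therefore resolves the extension by zero of the constant sheaf on $X\setminus Z$.

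Let $N$ be the normalizer of $T$. Taking $N$-equivariant cohomology gives a spectral sequence
$$E_1^{p,w}=\Bigl(\bigoplus_{F_\bullet}H_T^w(X_{F_p})\Bigr)^W\ \Longrightarrow\ H_N^{p+w}(X,Z).\tag{4.1.4.1}$$

Choose a maximal compact subgroup $G_c\subset G$ such that $T_c=G_c\cap T$ is a maximal torus, and put $N_c=G_c\cap N$. The same spectral sequence exists for any $N_c$-stable closed subset of $X$.

**4.1.5. Lemma.** *Let $O\simeq G_c/H$ be a $G_c$-orbit in $X$. Then $H^*_{N_c}(O,O\cap Z)$ is $\mathbb Q$ in degree zero if $H$ is finite, and is zero otherwise.*

*Proof.* If $H$ is finite, then $O\cap Z$ is empty, and $H^*_{N_c}(O)=H^*_{G_c}(O)=H^*(BH)=\mathbb Q$.

Otherwise, choose $x\in O$ so that its stabilizer $H$ has a maximal torus $S$ contained in $T_c$. Then $S=S_{F_x}\cap G_c$, and $F_x\ne0$. Let $\Gamma=N_H(S)/S$.

Fix a flat $F$. The orbits of $L_F\cap G_c$ on $O\cap X_F$ correspond to the $H$-conjugacy classes of those homomorphisms $\phi\colon S_F\cap G_c\to H$ that are given by conjugation in $G_c$. The stabilizer of such an orbit is the centralizer $Z_H(\phi)$.

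By conjugacy of maximal tori, each class has a representative with image in $S$, unique up to $\Gamma$. This representative is induced by an element of $W$, and $H^*(BZ_H(\phi))=H^*(BS)^{\Gamma_\phi}$. Consequently,
$$H^*_{T_c}(O\cap X_F)^{W_F}\simeq\Bigl(\bigoplus_{\phi\colon F\to F_x}H^*(BS)\Bigr)^\Gamma,$$
where $\phi$ runs over the linear maps induced by $W$. The component at $\phi=w^{-1}|_F$ is restriction to the point $\dot wx$, for a lift $\dot w\in N_c$. These isomorphisms therefore respect inclusions of flats and the action of $W$.

Now consider pairs consisting of a chain $F_\bullet$ and a map $\phi\colon F_p\to F_x$ induced by $W$. Applying $\phi$ identifies their $W$-orbits with chains of flats in $F_x$. The stabilizer of a pair is $W_{F_p}$, which acts trivially on the corresponding summand. So the first page of the spectral sequence for $O$ is
$$\bigl(C^\bullet(F_x)\otimes H^*(BS)\bigr)^\Gamma,$$
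and this complex is acyclic. ∎

**4.1.6. Proposition.** *Pullback gives an isomorphism of mixed Hodge structures*
$$H_c^*(M^{\mathrm s})=H^*(M,M\setminus M^{\mathrm s})\longrightarrow H_N^*(X,Z).$$

*Proof.* Points of $Z$ have infinite stabilizers, so they map to $M\setminus M^{\mathrm s}$. The pullback is thus defined, and it respects mixed Hodge structures. By Mayer–Vietoris, it suffices to prove that the analogous map is bijective over each affine open set $U\subset M$.

The preimage $X_U$ is affine. By theorems of Kempf–Ness and Neeman, in the form given by Schwarz [Sch], it has a closed $G_c$-stable real algebraic subset $Q$ with the following properties:

- $Q$ is a $G_c$-equivariant deformation retract of $X_U$.
- The map $Q\to U$ is proper, and each fibre is a single $G_c$-orbit contained in a closed $G$-orbit.
- For $x\in Q$, the stabilizer in $G$ is the complexification of the stabilizer in $G_c$.

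The retraction preserves each $X_F$, since this is the fixed locus of a subgroup of $G_c$. We may therefore replace $H_N^*(X_U,Z\cap X_U)$ by $H^*_{N_c}(Q,Z\cap Q)$.

Use a compact approximation of the Borel construction, so that its map to $U$ is proper. By proper base change, the direct image on $U$ that computes this relative cohomology has stalks $H^*_{N_c}(O,O\cap Z)$, where $O$ runs over the fibres of $Q\to U$. By Lemma 4.1.5 and 2.1.1(1), the stalk is $\mathbb Q$ over $U\cap M^{\mathrm s}$ and zero elsewhere. So pullback identifies this direct image with the extension by zero of $\mathbb Q_{U\cap M^{\mathrm s}}$. ∎

**4.1.7. Proof of Theorem 4.1.3.** By Lemma 2.2.3(2), we have
$$H_T^*(X_F)^{W_F}=H^*_{L_F}(X_F)=H^*(\mathcal B_F^{\mathrm{ss}})$$
for admissible $F$, and the other flats contribute nothing. Hence the first page of (4.1.4.1) is $K$. By Proposition 4.1.6, its abutment is $H_c^*(M^{\mathrm s})$.

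This spectral sequence is that of the cone of a map to $X$ from a semi-simplicial variety, whose terms are the disjoint unions of the $X_{F_p}$ over chains of non-zero flats. It is therefore a spectral sequence of mixed Hodge structures [Del].

By 3.1.1(2), the term $E_1^{p,w}$ is pure of weight $w$. Every differential after the first changes $w$, so it vanishes. Thus $E_2^{p,w}$ is the weight $w$ graded piece of $H_c^{p+w}(M^{\mathrm s})$. The last assertion is Poincaré duality. ∎

### 4.2 The resonance theorem

**4.2.1.** In this section, we determine the classes in $A$ of low degree that vanish on every $\mathcal B_F$ with $F\ne0$.

**4.2.2. The class $\Xi$.** For each admissible line $F$, choose a generator $\nu_F$, and put $l_F=(\nu_F,-)$. Define
$$\Xi=\prod_F\Bigl(l_F(d)\prod_{\alpha(\nu_F)>0}\alpha(t)^3\Bigr)\in R,$$
where $F$ runs over the admissible lines and $\alpha$ over the roots. The choices affect $\Xi$ only by a non-zero scalar. Its degree is $2c$, with $c$ as in 1.1.3.

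**4.2.3. Theorem.** *The element $\Xi$ lies in $A$. For $w<2g$, we have*
$$\mathrm{Gr}^{\mathsf W}_wH_c^w(M^{\mathrm s})\simeq\Xi\cdot A^{w-2c}.$$

The proof is given in 4.2.6.

**4.2.4. Localizing at a root.** Let $\Delta\in\mathbb Q[t]$ be the product of the positive roots, and put
$$\tilde A=A\otimes_{\mathbb Q[t]^W}\mathbb Q[t].$$
This is a free $\mathbb Q[t]$-module, and $\tilde A^W=A$. The Jacobian of the basic invariants is a constant multiple of $\Delta$, so 3.1.3 gives $\tilde A[\Delta^{-1}]=R[\Delta^{-1}]$. An element of this ring lies in $\tilde A$ if and only if it lies in the localization $\tilde A_\alpha$ at the prime $(\alpha(t))$, for every root $\alpha$.

Fix $\alpha$, and let $y_1,\dots,y_{\ell-1}$ be a basis of the linear forms vanishing on its coroot. Write
$$\tau=\alpha(t),\qquad\delta=\alpha(d),\qquad\varphi^j=\alpha(\psi^j),\qquad\sigma=\sum_{j\le g}\varphi^j\varphi^{j+g}.$$
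Then
$$\alpha(\mathbf x)^2=\tau^2+2\sum_j\chi^je_j+2\eta\,\omega,\qquad\text{where }\chi^j=\tau\varphi^j,\quad\eta=\tau\delta-\sigma .$$

The basic invariants are polynomials in the $y_i$ and $\alpha^2$. Their Jacobian in these variables is a constant multiple of $\Delta/\tau$, which is a unit at $(\tau)$. By 3.1.3,
$$\tilde A_\alpha=R'[\eta]\otimes\textstyle\bigwedge(\chi^1,\dots,\chi^{2g}),$$
where $R'$ is freely generated over $\mathbb Q[t]_{(\tau)}$ by the $y_i(d)$ and $y_i(\psi^j)$. Setting $\gamma=\sum_{j\le g}\chi^j\chi^{j+g}$, we obtain
$$\tau^3\delta=\tau^2\eta+\gamma.\tag{4.2.4.1}$$

**4.2.5. Lemma.** *Let $V_k\subset\bigwedge(\chi)$ be spanned by the products of at most $k$ elements from $\chi^1,\dots,\chi^{2g},\gamma$. Then multiplication by $\gamma^m$ is injective on $V_{g-m}$.*

*Proof.* In a fixed exterior degree, the subspaces $\gamma^a\bigwedge^b$ are nested. So each non-zero homogeneous piece of $V_{g-m}$ equals $\gamma^a\bigwedge^b$ for some $a+b\le g-m$. By the hard Lefschetz theorem for the exterior algebra, $\gamma^{a+m}$ is injective on $\bigwedge^b$, since $a+m\le g-b$. ∎

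**4.2.6. Proof of Theorem 4.2.3.** We first show that $\Xi\in A$. Fix a root $\alpha$, and write $l_F=k_F\alpha+y_F$, with $y_F$ in the span of the $y_i$. We have $k_F\ne0$ exactly when $\alpha(\nu_F)\ne0$. Let $m$ be the number of such lines. Then
$$\Xi=u\,q\,\Pi,\qquad q=\prod_{k_F=0}y_F(d),\qquad\Pi=\prod_{k_F\ne0}\tau^3\bigl(\delta+k_F^{-1}y_F(d)\bigr),$$
where $u\in\mathbb Q[t]$ is prime to $\tau$. By (4.2.4.1), we have
$$\Pi\in\tilde A_\alpha,\qquad\Pi\equiv\gamma^m\pmod\tau .$$
As $\alpha$ was arbitrary, $\Xi\in\tilde A$.

The reflection $s_\alpha$ permutes the admissible lines, so it multiplies $\Xi$ by a constant. The leading term of $\Xi$ in $\delta$ is $uq(\tau^3\delta)^m$, and $s_\alpha$ fixes both $q$ and $\tau^3\delta$. The constant is therefore $s_\alpha(u)/u$, and restriction to $\tau=0$ shows that it equals $1$. Hence $\Xi\in\tilde A^W=A$.

Now let $w<2g$. Every non-zero admissible flat contains an admissible line. By Theorem 4.1.3, Lemma 3.1.4 and 3.2.1, the space $\mathrm{Gr}^{\mathsf W}_wH_c^w(M^{\mathrm s})$ consists of those $a\in A^w$ that are divisible in $R$ by every $l_F(d)$. Multiples of $\Xi$ have this property.

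Conversely, let $a$ be such an element. The forms $l_F$ are pairwise non-proportional, so $a=\Xi h$ for a unique $h\in R[\Delta^{-1}]$, which is $W$-invariant. It remains to show that $h\in\tilde A_\alpha$ for every $\alpha$.

Filter $\tilde A_\alpha[\tau^{-1}]$ multiplicatively by
$$\mathcal F_k=\sum_iR'[\tau^{-1}]\,\eta^i\,V_{k-i}=\sum_iR'[\tau^{-1}]\,\delta^i\,V_{k-i},$$
with $V_k=0$ for $k<0$. The two sums agree by (4.2.4.1).

Expand a basic invariant $P$ in terms of the $y_i(\mathbf x)$ and $\alpha(\mathbf x)^2$. The elements $P(t)$, $b^j(P)$ and $f(P)$ are then $R'$-linear combinations of $1$, the $\chi^j$, $\gamma$ and $\eta$. So the generators of $A$ lie in $\mathcal F_1$. They have degree at least $2$ because $G$ is semisimple, and hence $a\in\mathcal F_g$.

The element $\tau^{-3m}\Pi$ is a monic polynomial of degree $m$ in $\delta$ over $R'$. Long division gives
$$h':=a/\Pi=uqh\in\mathcal F_{g-m}.$$

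Suppose that $h'\notin\tilde A_\alpha$, and take the least $k\ge1$ with $\tau^kh'\in\tilde A_\alpha$. The reduction of $\tau^kh'$ modulo $\tau$ is a non-zero element of $(R'/\tau)[\eta]\otimes V_{g-m}$. It is annihilated by $\gamma^m$, because $\Pi\cdot\tau^kh'=\tau^ka$. This contradicts Lemma 4.2.5.

Thus $h'\in\tilde A_\alpha$. Since $u$ is a unit and $q$ is not a zero divisor modulo $\tau$, we conclude that $h\in\tilde A_\alpha$. ∎

## 5 Applications

### 5.1 The tautological ring

**5.1.1.** Let $RH^*(M^{\mathrm s})\subset H^*(M^{\mathrm s})$ be the image of $A$. The stack of stable bundles is open in the smooth stack $\mathcal B^{\mathrm{ss}}$, whose cohomology is pure and is a quotient of $A$. Hence $RH^k(M^{\mathrm s})=\mathsf W_kH^k(M^{\mathrm s})$.

**5.1.2. Corollary.** *For $w<2g$, we have $\dim RH^{2D-w}(M^{\mathrm s})=\dim A^{w-2c}$. In particular:*

1. *If $g>c$, the tautological ring vanishes above degree $2D-2c$, and is one-dimensional in that degree.*
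2. *Every complete subvariety of $M^{\mathrm s}$ has codimension at least $\min(c,g)$.*

*Proof.* Poincaré duality pairs $\mathsf W_{2D-w}H^{2D-w}$ perfectly with $\mathrm{Gr}^{\mathsf W}_wH_c^w$. Since $\Xi$ is not a zero divisor in $R$, Theorem 4.2.3 gives the formula, and hence (1).

If $M^{\mathrm s}$ contains a complete subvariety of dimension $k$, then the $k$-th power of an ample class is a non-zero element of $\mathsf W_{2k}H^{2k}(M^{\mathrm s})$. So either $2D-2k\ge2g$ or $2D-2k\ge2c$. ∎

### 5.2 Isogenies

**5.2.1.** In the coprime case, Harder and Narasimhan [HN] showed that tensoring by $r$-torsion line bundles acts trivially on the cohomology of the moduli space with fixed determinant. We obtain an analogue for the non-compact stable locus.

**5.2.2. Corollary.** *Let $G'\to G$ be an isogeny, and let $\theta'\in\pi_1(G')$ map to $\theta$. Then the induced map of stable moduli spaces is an isomorphism on rational cohomology. In particular, $r$-torsion line bundles act trivially on the cohomology of the moduli space of stable bundles of rank $r$ with trivial determinant.*

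*Proof.* The cosets $\Lambda_{\theta'}$ and $\Lambda_\theta$ coincide in $\mathfrak t$, so the admissible flats agree. The two complexes $K$ are isomorphic by Lemma 3.2.2, so the Betti numbers agree by Theorem 4.1.3. The map of stable moduli spaces is a quotient by a finite group. Pullback is therefore injective, and hence bijective. For the last statement, apply this to $\mathrm{SL}_r\to\mathrm{PGL}_r$. ∎

### 5.3 Vector bundles

**5.3.1.** Let $M^{\mathrm s}(r,d)$ be the moduli space of stable vector bundles of rank $r$ and degree $d$, and let $J$ be the Jacobian of $C$. This space is the quotient by $J[r]$ of the product of $J$ and the moduli space with fixed determinant. Hence
$$H_c^*(M^{\mathrm s}(r,d))\simeq H^*(J)\otimes H_c^*(M^{\mathrm s}),$$
where $M^{\mathrm s}$ is the stable moduli space for $G=\mathrm{PGL}_r$ and $\theta=d\bmod r$. Theorem 4.1.3 thus applies to every rank and degree.

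The admissible lines are the unordered partitions $\{I,I^c\}$ of $\{1,\dots,r\}$ into two non-empty blocks such that $r$ divides $d|I|$. We have
$$c=3\sum_{\{I,I^c\}}|I|\,(r-|I|).$$
For $d=0$, each pair of indices is separated by $2^{r-2}$ partitions, so $c=3r(r-1)2^{r-3}$. For $r=2,3,4,5$, this equals $3,18,72,240$.

**5.3.2. Corollary.** *Suppose that $\gcd(r,d)=2$, so that $c=\frac38r^2\binom r{r/2}$. Put*
$$P_n(z)=\frac{\prod_{k=1}^n(1+z^{2k-1})^{2g}}{(1-z^{2n})\prod_{k=1}^{n-1}(1-z^{2k})^2},\qquad S(z)=\frac{P_{r/2}(z)^2+P_{r/2}(-z^2)}2 .$$
*Then, modulo $z^{2g}$,*
$$\sum_i\dim H_c^i(M^{\mathrm s}(r,d))\,z^i\equiv(1-z^2)\Bigl(zS(z)+\bigl((1+z)z^{2c}-z\bigr)P_r(z)\Bigr).$$

*Proof.* The non-zero admissible flats are lines, and they form a single $W$-orbit. So $K$ has two terms. Modulo $z^{2g}$, their Hilbert series are $P_r/P_1$ and $S/P_1$, by 3.1.1(1) and 3.2.1.

By Theorem 4.2.3, the kernel has Hilbert series $z^{2c}P_r/P_1$. The cokernel therefore has Hilbert series $\bigl(S-(1-z^{2c})P_r\bigr)/P_1$, and by Theorem 4.1.3 it contributes with its degree raised by one. Adding the two contributions and multiplying by $(1+z)^{2g}=(1-z^2)P_1$ gives the formula. ∎
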